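# Geometric well-posedness of the Einstein equations with an arbitrary timelike boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the initial boundary value problem for the vacuum Einstein equations is well posed when one prescribes the conformal class of the boundary metric $\gamma$ and the function $R_\gamma+2\lambda H$. Here $R_\gamma$ is the scalar curvature of the boundary, $H$ is its mean curvature, and $\lambda$ is a sufficiently large constant. We obtain existence, geometric uniqueness in Friedrich's sense, and continuous dependence, in every spacetime dimension at least three and for every cosmological constant. The data involve no gauge choice. Every smooth vacuum spacetime on a compact slab with timelike boundary is covered, with no convexity, umbilicity or smallness assumption.

## 1. Introduction

Let $\Sigma$ be a compact $d$-manifold, $d\ge2$, with boundary $S$. Put
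$$M=M_\tau=[0,\tau]\times\Sigma,\qquad \mathcal C=\mathcal C_\tau=[0,\tau]\times S,$$
with slices $\Sigma_t$, $S_t$ and $\Sigma=\Sigma_0$. A *metric* on $M$ is a smooth Lorentzian metric for which the slices are spacelike and $\mathcal C$ is timelike. We write $n$ for the outward unit normal of $\mathcal C$, $\gamma$ for the induced metric, $A=\frac12(\mathcal L_ng)|_{T\mathcal C}$ and $H=\operatorname{tr}_\gamma A$. The vacuum equations are
$$\operatorname{Ric}(g)=\Lambda'g,\qquad \Lambda'=\tfrac{2\Lambda}{d-1}.\tag{1.1}$$

### Previous results

Friedrich and Nagy [FN], and later Kreiss, Reula, Sarbach and Winicour [KRSW], found well-posed boundary conditions for (1.1). Their data depend on a gauge, so one cannot tell from two data sets whether they produce isometric spacetimes. Friedrich [F2] asked whether this *geometric uniqueness* problem "can be overcome without imposing conditions on the geometry of the boundary". He had solved it at anti-de Sitter infinity [F1]. For boundaries at finite distance, the best known results are as follows.

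* Fournodavlos and Smulevici proved existence and geometric uniqueness for totally geodesic [FS1] and umbilic [FS2] boundaries. These conditions leave no free functions on $\mathcal C$.
* An and Anderson [AA3] proved well-posedness for Dirichlet data $\gamma$ under a convexity assumption: the Brown–York tensor $H\gamma-A$ must be Lorentzian up to sign. Without an assumption the Dirichlet problem is ill posed, for example where $A=0$ [AA2].
* They also treated general boundaries, using an auxiliary wave map [AA1] or data that are not fully geometric [AA4].
* The data $([\gamma],H)$ were conjectured to be well posed in general [AA2]. Liu, Reall, Santos and Wiseman [LRSW] showed that the linearized problem is ill posed in a round Minkowski cavity, as are the variants introduced in [LSW]. See [AA5, AAG] for further linear results.

Finding fully geometric data that are well posed for general boundaries is described as a longstanding open question in [AA5].

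### The result

Fix $\lambda\in\mathbb R$. We impose
$$[\gamma]=[\sigma],\qquad R_\gamma+2\lambda H=s\qquad\text{on }\mathcal C,\tag{1.2}$$
where the Lorentzian conformal class $[\sigma]$ and the function $s$ are given. On solutions of (1.1), the Gauss equation turns the second condition into
$$H^2-|A|^2+2\lambda H+2\Lambda=s.\tag{1.3}$$
So the data are pointwise algebraic functions of $(\gamma,A)$. The ill-posed data $([\gamma],H)$ are the formal limit $\lambda\to\infty$.

A *data set* is $\mathcal D=(q,K,\alpha,[\sigma],s)$. Here $q,K$ are the first and second fundamental forms of $\Sigma$, and $\alpha=g(\nu,n)$ on $S$ is the corner angle, with $\nu$ the future unit normal of $\Sigma$.

A *formal solution* is a metric that induces $(q,K,\alpha)$ and satisfies (1.1) and (1.2) to infinite order at $t=0$. The data are *compatible* if a formal solution exists. This necessary condition expresses the constraint equations and the corner conditions. It involves $([\sigma],s)$ only through its Taylor series along $S$.

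Define
$$P=(H+\lambda)\gamma-A,$$
with indices raised by $\gamma$. A metric is *admissible* at a point of $\mathcal C$ if

* $P(dt,dt)<0$, and
* for some future timelike vector $T$ tangent to $\mathcal C$, the form $P$ is positive definite on the covectors annihilating $T$.

This is an open condition. The possible $T$ form an open convex cone, so $T$ can be chosen smoothly. Compatible data are called admissible if they have a formal solution that is admissible along $S$.

**Theorem.**

1. **Existence.** Every admissible compatible data set is induced by a smooth solution of (1.1), (1.2) on some $M_\tau$.
2. **Geometric uniqueness.** Let $g,g'$ be solutions with admissible data $\mathcal D,\mathcal D'$. Suppose that diffeomorphisms $\Sigma\to\Sigma'$ and $\mathcal C\to\mathcal C'$, agreeing on $S$, carry $\mathcal D$ to $\mathcal D'$. Then, near $\Sigma$, they extend to an isometry between neighbourhoods of $\Sigma$ in $M$ and of $\Sigma'$ in $M'$.
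3. **Continuous dependence.** Let $g$ be a solution on $M_\tau$, admissible on all of $\mathcal C_\tau$. If compatible data $\mathcal D_j$ converge in $C^\infty$ to the data of $g$, then for large $j$ they are induced by solutions $g_j$ on the whole of $M_\tau$, and $g_j\to g$ in $C^\infty$.
4. **Generality.** Every metric on $M_\tau$ is admissible on $\mathcal C_\tau$ for all sufficiently large $\lambda$. Every solution $(q,K)$ of the constraints, with any angle $\alpha$, is part of an admissible compatible data set for all sufficiently large $\lambda$.

Thus every vacuum spacetime with compact timelike boundary is determined near $\Sigma$ by gauge-independent data, and its boundary data can be varied freely away from the corner.

The threshold for $\lambda$ is explicit. Let $\kappa_i$ be the eigenvalues of $A$ restricted to $S_t$, and take $T$ normal to $S_t$. Admissibility holds whenever
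$$\lambda>-\sum_i\kappa_i\qquad\text{and}\qquad\lambda>\max_i\kappa_i-H.\tag{1.4}$$
For a flat wall, or for the cavity of [LRSW], every $\lambda>0$ works. In general the threshold depends on the size of $A$, and we do not claim that one value of $\lambda$ serves all spacetimes at once.

### Method

Following [AA3], we split a linearized solution into a wave $h$ and a normal displacement $\varphi$ of the boundary (compare [Al]), and we use the Nash–Moser theorem. By (1.3), $\varphi$ solves a wave equation on $\mathcal C$ with principal part $P$. This equation is coupled to components of $h$ that satisfy Neumann conditions. Estimating the two separately loses derivatives.

The main observation is that, in a suitable gauge, the same tensor $P$ appears in the Neumann condition. The dangerous terms then cancel in the total energy. The one component of $h$ whose energy has the wrong sign is given a Sommerfeld condition, of the type used in [KRSW], by means of the remaining gauge freedom.

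We also use an auxiliary one-form as in [BLPZ]. As in [FS2], a constraint equation on $\mathcal C$ supplies a boundary condition for the gauge.

## 2. Conventions and quoted results

All fields are smooth. A field is *flat* if it vanishes to infinite order at $t=0$. Fix a collar coordinate $r$ at $\mathcal C$ and a cutoff $\chi(r)$ equal to $1$ near $\mathcal C$. Fields on $\mathcal C$ are extended to $M$ independently of $r$ and multiplied by $\chi$.

Indices $a,b$ are tangential to $\mathcal C$, and $D$ is the tangential covariant derivative. In equations, $O(\cdots)$ denotes a linear expression in the listed quantities with smooth coefficients. The norm $\|\cdot\|_m$ is the $H^m$ norm on $M$ or on $\mathcal C$, according to where the field is defined.

For an admissible metric we normalize $T$ to unit length and extend it to a future timelike field on $M$. For nearby metrics we keep its direction fixed. Let $\mathcal H\subset T^*\mathcal C$ be the annihilator of $T$, on which $\gamma$ is positive definite. The projection onto $\mathcal H$ is $\xi^\perp=\xi+\xi(T)T^\flat$.

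We use two standard results.

**(W) Wave equations** [Sa, BS, KRSW]. Consider $\Box_gU=O(U,\nabla U)+f$ for a section of a vector bundle that splits along $\mathcal C$. Impose a Dirichlet condition on one summand, and conditions
$$(\nabla_n+a_iT)U_i=O(U)+f_i,\qquad a_i>0,$$
on the others. For flat data there is a unique flat solution.

In the pure Dirichlet case, $\|U\|_{m+1}\le C(\|f\|_m+\|U|_{\mathcal C}\|_{m+1})$, uniformly as $\tau$ decreases. A semilinear Dirichlet problem that is solved by $U=0$ up to flat errors has a flat solution for a short time. Linear wave equations on $\mathcal C$ for which the $S_t$ are spacelike are also uniquely solvable in flat functions.

**(NM) Nash–Moser** [H, Theorems II.3.1.1 and III.1.1.3]. If a smooth tame family of linear maps has a continuous tame family of inverses, then the inverses form a smooth tame family. A smooth tame map between tame Fréchet spaces whose derivative has a smooth tame family of right inverses is locally surjective, and hence open.

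The spaces of smooth sections over $M$ or $\mathcal C$, and their subspaces of flat sections, are tame. Indeed, Seeley extension operators exhibit them as tame direct summands of spaces of sections over closed manifolds.

## 3. The linear system

Let $g$ be admissible on $\mathcal C$. Let $U$ be a section of a vector bundle over $M$ that splits over the collar as $\mathcal U\oplus\mathbb R\oplus\mathcal H$. Let $y,z$ be its last two components multiplied by $\chi$, and put $u=U-y-z$. We use a fixed connection which, over the collar, is a product and preserves the splitting. We write $Tz=\nabla_Tz$ and $\operatorname{div}z=\gamma^{ab}D_az_b$.

The unknown is $W=(U,\varphi,\psi)$, where $\varphi,\psi$ are functions on $\mathcal C$. The first equation below holds on $M$ and the others on $\mathcal C$:

$$\Box_gU=O(U,\nabla U,\varphi,D\varphi)+f_1,\tag{L1}$$
$$u=O(y,\varphi,\psi)+f_2,\tag{L2}$$
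$$\nabla_ny+Ty-\varepsilon\operatorname{div}z=\varepsilon\,O(\nabla_nu,Dy)+O(U,\varphi,D\varphi)+f_3,\tag{L3}$$
$$\nabla_nz+(dy)^\perp+2(P\,d\varphi)^\perp=O(U,\varphi)+f_4,\tag{L4}$$
$$P^{ab}D_aD_b\varphi+P^{ab}D_az_b=O(\nabla_nu,Dy,U,\varphi)+f_5,\tag{L5}$$
$$\Box_\gamma\psi=O(\nabla_nu,U,\varphi,D\varphi,\psi)+f_6.\tag{L6}$$

Let $c_m$ be $1$ plus the $C^{m+3}$ norm of all the coefficients.

**Proposition 1.** There is $\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$ and flat $f$, the system has a unique flat solution, and
$$\|W\|_{m+1}\le C_{m,\varepsilon}\big(\|f\|_{m+2}+c_m\|f\|_2\big).\tag{3.1}$$
The constants $\varepsilon_0$ and $C_{m,\varepsilon}$ are uniform when $c_0$ is bounded and the timelike, spacelike and admissibility conditions hold uniformly. For fixed coefficients, $\|W\|_{m+1}\le C\|f\|_{m+2}$ holds on every $M_\eta$, $\eta\le\tau$, with $C$ independent of $\eta$.

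To construct solutions we embed the system in a family. For $0\le\delta\le1$ put
$$L_0W=\big(\Box_gU,\ u,\ \nabla_ny+Ty,\ \nabla_nz+\delta Tz,\ P^{ab}D_aD_b\varphi,\ \Box_\gamma\psi\big).$$
Let $L'W$ collect all remaining terms containing $W$, moved to the left, and set $L_\theta=L_0+\theta L'$ for $0\le\theta\le1$. Our system is the case $\theta=1$, $\delta=0$.

### 3.1 Energy inequalities

Let $\mu$ be large. We write $\|\cdot\|_M$ and $\|\cdot\|_{\mathcal C}$ for the $L^2$ norms with weight $e^{-2\mu t}$, and $\langle\cdot,\cdot\rangle$ for the weighted inner product on $(\mathcal C,\gamma)$. Put
$$E(w)=\mu\int_Me^{-2\mu t}\big(|\nabla w|^2+\mu^2|w|^2\big)+e^{-2\mu\tau}\int_{\Sigma_\tau}\big(|\nabla w|^2+\mu^2|w|^2\big),$$
where $|\nabla w|$ is a positive definite norm of all first derivatives. Define $e(\varphi)$ in the same way using $\mathcal C$, $S_\tau$ and $D$. All fields in this section are flat. The trace inequality gives
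$$\mu^2\|w\|_{\mathcal C}^2+\mu e^{-2\mu\tau}\int_{S_\tau}|w|^2\le CE(w).\tag{3.2}$$

For a vector field $B^i$ with values in symmetric endomorphisms, consider the current
$$J_i=\nabla_iw\cdot B^j\nabla_jw-\tfrac12\nabla^jw\cdot B_i\nabla_jw.$$
Its divergence is $\Box_gw\cdot B^j\nabla_jw$, up to terms bounded by $C(|\nabla w|^2+|w|^2)$. We integrate $\operatorname{div}(e^{-2\mu t}J)$ for three choices of $B$, and write $I(w)=\|\Box_gw\|_M\|\nabla w\|_M$.

The choice $B=T$ gives
$$cE(w)\le\langle\nabla_nw,Tw\rangle+CI(w).\tag{3.3}$$
Here the undifferentiated terms of $E$ are controlled by integrating $\partial_t(e^{-2\mu t}|w|^2)$.

An extension of $n$ gives the Rellich inequality
$$\Big|\,\|\nabla_nw\|_{\mathcal C}^2+\|Tw\|_{\mathcal C}^2-\|(Dw)^\perp\|_{\mathcal C}^2\Big|\le C\big(E(w)+I(w)\big).\tag{3.4}$$

For $w=(y,z)$, the operator $B^j\nabla_jw=(\operatorname{div}z,(dy)^\perp)$ has symmetric coefficients and is tangential. It gives
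$$\big|\langle\nabla_ny,\operatorname{div}z\rangle+\langle\nabla_nz,(dy)^\perp\rangle\big|\le C\big(E(y)+E(z)+I(y,z)\big).\tag{3.5}$$

On $\mathcal C$ we use the current $J^a=P^{ab}D_b\varphi\,T\varphi-\frac12T^aP(d\varphi,d\varphi)$. Writing $d\varphi=p\,dt+\xi$ with $\xi\in\mathcal H$, we find
$$-J(dt)=\tfrac12(Tt)\big(-P(dt,dt)\,p^2+P(\xi,\xi)\big).$$
This is positive definite by admissibility. The same holds with $\gamma$ in place of $P$, so
$$c\,e(\varphi)\le-\langle P^{ab}D_aD_b\varphi,T\varphi\rangle,\qquad c\,e(\psi)\le-\langle\Box_\gamma\psi,T\psi\rangle.\tag{3.6}$$

**Lemma 2.** Let $X,X'$ be vector fields on $\mathcal C$, let $w,w'$ be functions on $M$, and let $\varphi$ be a function on $\mathcal C$. Then
$$|\langle w,Xw'\rangle|\le C\mu^{-1}E(w)^{1/2}E(w')^{1/2},\tag{3.7}$$
$$|\langle Xw,X'w'\rangle-\langle X'w,Xw'\rangle|\le CE(w)^{1/2}E(w')^{1/2},\tag{3.8}$$
$$|\langle Xw,X'\varphi\rangle-\langle X'w,X\varphi\rangle|\le C\mu^{-1/2}E(w)^{1/2}e(\varphi)^{1/2}.\tag{3.9}$$

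*Proof.* Write $\langle w,Xw'\rangle$ as the integral of $\partial_r(\chi e^{-2\mu t}w\,Xw')$ over the collar. Integrate the term containing $X\partial_rw'$ by parts along $X$. The result is bounded by
$$C\int_Me^{-2\mu t}(|\nabla w|+\mu|w|)|\nabla w'|+Ce^{-2\mu\tau}\int_{\Sigma_\tau}|w||\nabla w'|,$$
which proves (3.7).

In (3.8), move the derivatives off $w$ by integration by parts on $\mathcal C$. The second derivatives of $w'$ cancel, leaving
$$\langle w,(\mu X_1+X_2)w'\rangle+e^{-2\mu\tau}\int_{S_\tau}w\,X_3w'.$$
The fields $X_i$ do not depend on $\mu$. The field $X_3$ is a multiple of $(Xt)X'-(X't)X$, so it is tangent to $S_\tau$. Apply (3.7) to the first term, and the same collar argument on $\Sigma_\tau$ to the second.

For (3.9), use the same formula with $w'=\varphi$, then Cauchy–Schwarz and (3.2). ∎

The lemma applies to $z$ after writing $z=\sum z^i\zeta_i$, with finitely many fixed sections $\zeta_i$ spanning $\mathcal H$ and functions $z^i$ linear in $z$.

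### 3.2 The basic estimate

Suppose $L_\theta W=f$. Put $Y=\|Dy\|_{\mathcal C}$ and
$$N=E(u)+E(y)+E(z)+e(\varphi)+e(\psi)+\|\nabla_nu\|^2_{\mathcal C}+Y^2+\delta\|Tz\|_{\mathcal C}^2,$$
$$F=\|f_1\|_M^2+\|Df_2\|^2_{\mathcal C}+\sum_{j=3}^6\|f_j\|_{\mathcal C}^2+\min\big\{\mu^{-2}E(\tilde f_4),\ \delta^{-1}\|f_4\|_{\mathcal C}^2\big\}.$$
Here $\tilde f_4$ is any flat extension of $f_4$. The second entry of the minimum is omitted if $\delta=0$.

**Lemma 3.** If $\varepsilon$ is small and $\mu\ge\mu_0(\varepsilon)$, then $N\le C_\varepsilon F$, uniformly in $\theta$, $\delta$ and $\mu$.

*Proof.* The constants $c,C$ below are independent of $\varepsilon,\theta,\delta,\mu$. Let $\mathcal R$ denote any quantity bounded by
$$C_\varepsilon\big(\mu^{-1/2}N+(FN)^{1/2}+F\big).$$
The norms of $U,\nabla U$ on $M$, and of $U,\varphi,D\varphi,\psi,D\psi$ on $\mathcal C$, are at most $C\mu^{-1/2}N^{1/2}$. By (L1), all the terms $I(\cdot)$ are therefore of type $\mathcal R$.

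*Step 1: $u$ and $\psi$.* Together, (3.3) and (3.4) give $E(u)+\|\nabla_nu\|_{\mathcal C}^2\le C(\|Du\|_{\mathcal C}^2+I(u))$. Using (L2) for $u$, and (3.6) and (L6) for $\psi$, we get
$$E(u)+\|\nabla_nu\|^2_{\mathcal C}\le CY^2+\mathcal R,\qquad e(\psi)\le\mathcal R.\tag{3.10}$$

*Step 2: the cancellation.* Add $\varepsilon^{-1}$ times (3.3) for $y$, (3.3) for $z$, and twice (3.6) for $\varphi$. Substituting (L3)–(L5) gives
$$
\begin{aligned}
c\big(\varepsilon^{-1}E(y)&+E(z)+e(\varphi)\big)+\varepsilon^{-1}\|Ty\|^2_{\mathcal C}+\delta\|Tz\|^2_{\mathcal C}\\
\le{}&\theta\big[\langle\operatorname{div}z,Ty\rangle-\langle(dy)^\perp,Tz\rangle\big]\\
&+2\theta\big[\langle P^{ab}D_az_b,T\varphi\rangle-\langle(P\,d\varphi)^\perp,Tz\rangle\big]\\
&+\langle O(U,\varphi)+f_4,Tz\rangle+C\big(\|\nabla_nu\|_{\mathcal C}+Y\big)Y+\mathcal R.
\end{aligned}
$$
By (3.8), the first bracket is at most $CE(y)^{1/2}E(z)^{1/2}+\mathcal R$. For small $\varepsilon$ the product is absorbed on the left. By (3.9), the second bracket is of type $\mathcal R$. The next term is of type $\mathcal R$ by (3.7), or by Cauchy–Schwarz for $f_4$ when the second entry of the minimum is used. With (3.10) we obtain
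$$\varepsilon^{-1}\big(E(y)+\|Ty\|_{\mathcal C}^2\big)+E(z)+e(\varphi)+\delta\|Tz\|_{\mathcal C}^2\le CY^2+\mathcal R.\tag{3.11}$$

*Step 3: the normal derivative of $y$.* By (L3), (L4), (3.10) and (3.11),
$$\|\nabla_ny-\varepsilon\theta\operatorname{div}z\|^2_{\mathcal C}\le C\varepsilon Y^2+\mathcal R,\qquad\|\nabla_nz\|^2_{\mathcal C}\le CY^2+\mathcal R.$$
The second bound, (3.5) and (3.11) give $|\langle\nabla_ny,\operatorname{div}z\rangle|\le CY^2+\mathcal R$. Hence
$$\|\nabla_ny\|^2_{\mathcal C}\le\|\nabla_ny-\varepsilon\theta\operatorname{div}z\|_{\mathcal C}^2+2\varepsilon\theta\langle\nabla_ny,\operatorname{div}z\rangle\le C\varepsilon Y^2+\mathcal R.$$

*Step 4: conclusion.* By (3.4), Step 3 and (3.11),
$$Y^2\le C\big(\|Ty\|_{\mathcal C}^2+\|\nabla_ny\|_{\mathcal C}^2+E(y)\big)+\mathcal R\le C\varepsilon Y^2+\mathcal R.$$
Fix $\varepsilon$ with $C\varepsilon\le\frac12$. Then $Y^2\le\mathcal R$, so $N\le\mathcal R$ by (3.10) and (3.11). Taking $\mu$ large proves the lemma. ∎

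### 3.3 Proof of Proposition 1

Uniqueness follows from Lemma 3.

*Higher derivatives.* Choose finitely many vector fields that, near $\mathcal C$, are independent of $r$ and span the tangent spaces of its level sets. Choose them also to span $TM$ outside a thin collar. Put
$$N_m^2=\sum_{j\le m}\big(E(\nabla^jU)+e(D^j\varphi)+e(D^j\psi)\big).$$
If $X^m$ is a product of $m$ derivatives along these fields, then $L_\theta X^mW=X^mf+[L_\theta,X^m]W$. The commutator contains derivatives of at most the following orders.

| Equation | Order in $U$ | Order in $\varphi,\psi$ |
|---|---|---|
| (L1) | $m+1$ | $m+1$ |
| (L2) | $m-1$ | $m-1$ |
| (L3), (L4) | $m$ | $m$ |
| (L5), (L6) | $m$ | $m+1$ |

Extend the commutator in (L4) to $M$ by the same differential expression, multiplied by $\chi$. By (3.2), the contribution of all commutators to $F^{1/2}$ is at most
$$C_m\mu^{-1/2}N_m+C_{m,\mu}\sum_{j<m}c_{m-j}N_j.$$
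The top-order terms contain at most two derivatives of the coefficients, so $C_m$ depends on them only through $c_0$.

Lemma 3 now bounds the energy of $X^mW$. Since $g^{rr}>0$ near $\mathcal C$, equation (L1) can be solved for $\nabla_r^2U$. This controls the remaining derivatives, by induction on the number of $r$-derivatives. Taking $\mu$ large in terms of $m$ and $c_0$, we obtain
$$N_m\le C_m\Big(\|f\|_{m+2}+\sum_{j<m}c_{m-j}\big(N_j+\|f\|_{j+2}\big)\Big).$$

Norms with different $\mu$ are equivalent, and interpolation gives $c_ic_j\le Cc_{i+j}$. By induction,
$$N_m\le C_m\sum_{j\le m}c_{m-j}\|f\|_{j+2}.$$
The constants remain valid when the system is restricted to $M_\eta$. One more interpolation gives (3.1), uniformly in $\theta$ and $\delta$.

*Existence.* Fix $\delta>0$. Let $\mathcal F_m$ be the completion of the flat data in the norm $\|f_2\|_{m+1}+\sum_{j\ne2}\|f_j\|_m$.

Repeat the preceding argument with the second entry of the minimum in $F$. It bounds $\|W\|_{m+1}$, and the $H^m(\mathcal C)$ norms of $\nabla_nu$, $Dy$ and $Tz$, by $C_{m,\delta}\|f\|_{\mathcal F_m}$. Equation (L4) and the Rellich inequality for $X^mz$ then give the same bound for $\nabla_nz$ and $Dz$. Therefore
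$$\|L'W\|_{\mathcal F_m}\le C_{m,\delta}\|L_\theta W\|_{\mathcal F_m},\qquad0\le\theta\le1.\tag{3.12}$$

By (W), $L_0$ is invertible on flat fields. By (3.12), $G=L'L_0^{-1}$ extends to a bounded operator on $\mathcal F_m$, and $\|f\|\le C\|(1+\theta G)f\|$ uniformly in $\theta$. The method of continuity shows that $1+G$ is invertible on every $\mathcal F_m$. It is thus invertible on their intersection, which is the space of flat smooth data.

So $L_1W=f$ has a flat solution for each $\delta>0$. The bounds (3.1) are uniform in $\delta$, and a subsequence converges in $C^\infty$ as $\delta\to0$. Its limit solves (L1)–(L6). ∎

## 4. Reduction of the Einstein equations

Introduce two more unknowns: a one-form $V$ on $M$ and a function $\omega$ on $\mathcal C$. Write $V_n=V(n)$, and let $\top$ denote pullback to $\mathcal C$. Define $\mathcal P(g,V,\omega)=(B_0,\dots,B_4)$ by
$$
\begin{aligned}
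B_0&=\operatorname{Ric}(g)-\Lambda'g-\nabla_{(i}V_{j)},\\
B_1&=e^{-2\omega}\gamma,\\
B_2&=H^2-|A|^2+2\lambda H+2\Lambda,\\
B_3&=R_\gamma+2\lambda H+2\lambda V_n,\\
B_4&=V^\top+\varepsilon V_nT^\flat.
\end{aligned}
$$
We shall solve
$$\mathcal P(g,V,\omega)=(0,\sigma,s,s,0).\tag{4.1}$$
Every solution of (1.1), (1.2) solves (4.1) with $V=0$. The converse also holds.

**Lemma 4.** If (4.1) holds and $V$ is flat, then $V=0$. Hence $g$ solves (1.1) and (1.2).

*Proof.* The contracted Bianchi identity and $B_0=0$ give $\Box_gV+\operatorname{Ric}(V)=0$. Let $\operatorname{Ein}$ be the Einstein tensor. The Gauss equation and $B_2=B_3$ give
$$2(\operatorname{Ein}+\Lambda g)(n,n)=H^2-|A|^2-R_\gamma+2\Lambda=2\lambda V_n.$$
By $B_0=0$ and $B_4=0$, the left side also equals
$$2(\nabla_nV)(n)-\operatorname{div}_gV=\nabla_nV_n-D^aV^\top_a+O(V)=\nabla_nV_n+\varepsilon TV_n+O(V).$$
Thus $(\nabla_n+\varepsilon T)V_n=O(V)$ on $\mathcal C$. The complementary components $V^\top+\varepsilon V_nT^\flat$ vanish there. By (W), $V=0$. ∎

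**Proposition 5.** Let $g_*$ be admissible on $\mathcal C$, not necessarily Einstein, and let $\omega_*$ be a function on $\mathcal C$. Fix $\varepsilon$ sufficiently small. For $(g,V,\omega)$ near $(g_*,0,\omega_*)$, the derivative $\mathcal P'(g,V,\omega)$, acting between flat fields, has a smooth tame family of right inverses.

*Proof.* For a symmetric tensor $h$ put $\bar h=h-\frac12(\operatorname{tr}_gh)g$ and $\beta(h)=\operatorname{div}_g\bar h$. Extend $n$ as the unit normal to the level sets of $r$. We solve $\mathcal P'(\dot g,\dot V,\dot\omega)=(b_0,\dots,b_4)$ with the ansatz
$$\dot g=h+\mathcal L_Zg,\qquad\dot V=\beta(h)+\mathcal L_ZV,\qquad Z=\chi\varphi\,n.\tag{4.2}$$
Set $U=h$. Near $\mathcal C$ put $v=h(n,\cdot)^\top$ and
$$u=(h^\top,\operatorname{tr}_gh),\qquad y=v(T),\qquad z=v^\perp,\qquad\psi=(d-1)\dot\omega+\lambda\varphi.$$
Then $(u,y,z)$ determines $h$, and $v=z-yT^\flat$. Both $\nabla_nh_{ab}$ and $\nabla_nh_{nn}$ are $O(\nabla_nu,U)$.

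*The interior equation.* We have $\operatorname{Ric}'(h)=-\frac12\Box_gh+\nabla_{(i}\beta(h)_{j)}+O(h)$. Since $B_0$ is covariant under diffeomorphisms,
$$\dot B_0=-\tfrac12\Box_gh+O(h,\nabla h)+\mathcal L_ZB_0.$$
The last term is $O(\varphi,D\varphi)$, so $\dot B_0=b_0$ has the form (L1).

*Boundary variations.* The standard variation formulas give
$$\dot\gamma=h^\top+2\varphi A,\qquad\dot A_{ab}=\tfrac12\nabla_nh_{ab}-D_{(a}v_{b)}-D_aD_b\varphi+O(h,\varphi).\tag{4.3}$$
Splitting $\operatorname{div}_g\bar h$ into normal and tangential derivatives gives
$$\dot V_a=\nabla_nv_a+D^b\bar h^\top_{ab}+V_nD_a\varphi+O(h,\varphi),\tag{4.4}$$
$$(V_n)^{\textstyle\cdot}=\nabla_n\bar h_{nn}+D^av_a+O(h,\varphi,D\varphi).\tag{4.5}$$

*The Dirichlet components.* With $b=e^{2\omega}b_1$, the equation $\dot B_1=b_1$ reads
$$h^\top=2\dot\omega\gamma-2\varphi A+b.\tag{4.6}$$
Having introduced the unknown $\varphi$, we impose one more boundary condition:
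$$\tfrac12\operatorname{tr}_gh=2\dot\omega-y-(2H+2\lambda-V_n)\varphi.\tag{4.7}$$
Equations (4.6) and (4.7) have the form (L2). They imply the key identity
$$\bar h^\top=2\varphi P+(y-V_n\varphi)\gamma+b.\tag{4.8}$$

*The equation $\dot B_4=b_4$.* Inserting (4.8) into (4.4) gives
$$\dot V^\top=\nabla_nv+dy+2P\,d\varphi+O(h,\varphi)+\operatorname{div}_\gamma b.$$
The variation of $T^\flat$ is $O(h,\varphi)$. With (4.5) we obtain
$$
\begin{aligned}
\dot B_4={}&\nabla_nv+dy+2P\,d\varphi+O(h,\varphi)+\operatorname{div}_\gamma b\\
&+\varepsilon\big(\nabla_n\bar h_{nn}+\operatorname{div}z-Ty+O(D\varphi)\big)T^\flat.
\end{aligned}
$$
Evaluation on $T$ gives (L3), because $T^\flat(T)=-1$. Projection to $\mathcal H$ gives (L4).

*The equation $\dot B_2=b_2$.* We have $\dot B_2=2P^{ab}\dot A_{ab}+O(\dot\gamma)$. By (4.3),
$$-\tfrac12\dot B_2=P^{ab}D_aD_b\varphi+P^{ab}D_az_b-P(dy,T^\flat)-\tfrac12P^{ab}\nabla_nh_{ab}+O(h,\varphi).$$
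This gives (L5).

*The equation $\dot B_3=b_3$.* Since $\dot\gamma=2\dot\omega\gamma+b$,
$$\dot R_\gamma=-2(d-1)\Box_\gamma\dot\omega-2R_\gamma\dot\omega+R'_\gamma(b).$$
By (4.3) and (4.5), the terms $D^av_a$ cancel in the variation of $H+V_n$. Therefore
$$\dot B_3=-2\Box_\gamma\psi+\lambda\nabla_nh_{nn}+O(h,\varphi,D\varphi,\psi)+R'_\gamma(b),$$
which gives (L6).

We have shown that, for the ansatz (4.2), the linearized equations together with (4.7) are equivalent to a system (L1)–(L6). Its data $f$ are linear in the $b_j$ and their derivatives of order at most two. Its coefficients are smooth functions of finitely many derivatives of $(g,V,\omega)$, bounded uniformly for $0<\varepsilon\le1$.

A bundle automorphism depending smoothly and pointwise on $g$ identifies the splitting $(u,y,z)$ with that of $g_*$. So the bundles may be regarded as fixed, and Proposition 1 applies with a single $\varepsilon$ near $(g_*,0,\omega_*)$.

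The solution operators are tame by (3.1). They are continuous by (3.1) and the identity $L^{-1}-\tilde L^{-1}=L^{-1}(\tilde L-L)\tilde L^{-1}$. By (NM) they are smooth tame. Composing with (4.2) and $\dot\omega=(\psi-\lambda\varphi)/(d-1)$ gives the right inverses. ∎

**Corollary 6.** Let $p_*=(g_*,0,\omega_*)$ be as above. Suppose that $p_j\to p_*$ in $C^\infty$, and that $\rho_j$ are flat and tend to $0$ in $C^\infty$. For large $j$ there are flat $X_j\to0$ with $\mathcal P(p_j+X_j)=\mathcal P(p_j)+\rho_j$.

*Proof.* For smooth $p$ and flat $X$, consider the smooth tame map
$$(p,X)\longmapsto\big(p,\ \mathcal P(p+X)-\mathcal P(p)\big).$$
Its second component is flat. Its derivative is triangular, so Proposition 5 provides smooth tame right inverses. By (NM), it maps every neighbourhood of $(p_*,0)$ onto a neighbourhood of $(p_*,0)$. ∎

## 5. Taylor series at the corner

Fix a manifold $\tilde\Sigma$ containing $\Sigma$ in its interior. Extend a formal solution $g$ smoothly beyond $M\subset\mathbb R\times\tilde\Sigma$. The extension need not be Einstein.

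Gaussian normal coordinates give an embedding $\Theta$ of a neighbourhood of $\Sigma$ in $M$ into $\mathbb R\times\tilde\Sigma$, with
$$\Theta|_\Sigma=\mathrm{id},\qquad g=\Theta^*\hat g,\qquad\hat g=-dt^2+q_t.$$
Put $\iota=\Theta|_{\mathcal C}$. Being a formal solution for given data is a condition only on the Taylor series of $\hat g$ along $\Sigma$ and of $\iota$ along $S$.

**Lemma 7.** For admissible compatible data, these two Taylor series are determined by the data. Each coefficient depends continuously on the data in $C^\infty$.

*Proof.* The spatial Einstein equations express $\partial_t^2q_t$ through $\partial_tq_t$, $q_t$ and spatial derivatives of $q_t$. This determines the series of $\hat g$.

On $\mathcal C$ choose Gaussian coordinates $(x^0,x^I)$ for $\sigma$, based on $S$, and write $\iota_a=\partial_a\iota$. The conformal condition gives, to infinite order along $S$,
$$\hat g(\iota_0,\iota_I)=0,\qquad\hat g(\iota_0,\iota_0)=-\tfrac1{d-1}\sigma^{IJ}\hat g(\iota_I,\iota_J).\tag{5.1}$$
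On $S$ the map $\iota$ is the inclusion. The future-directed vector $\iota_0$ is determined there by (5.1) and $\alpha$.

Differentiating (5.1) in $x^0$ expresses the tangential components of $\hat\nabla_0\iota_0$ through $\iota$, $\partial\iota$ and $\partial_I\partial\iota$. The normal component is $-A_{00}$. Equation (1.3) is affine in $A_{00}$, with coefficient
$$2\gamma^{00}\big(\gamma^{IJ}A_{IJ}+\lambda\big)=2P^{00}.$$
On $S$ this coefficient is already determined by the data, and it is nonzero by admissibility. The other components of $A$ involve only $\iota$, $\partial\iota$ and $\partial_I\partial\iota$.

Hence, to infinite order,
$$\partial_0^2\iota=\mathcal G(x,\iota,\partial\iota,\partial_I\partial\iota),$$
where $\mathcal G$ is built smoothly from $s$ and the first jets of $\sigma$ and $\hat g$. This determines all $\partial_0^k\iota|_S$ recursively and continuously. ∎

We also need a way to change the boundary values of $\Theta$. Let $\iota'$ equal $\iota$ on $S$. Near $S$ write $\iota'=\exp_\iota w$ for an auxiliary Riemannian metric. Extend $w$ along the collar by parallel transport and put
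$$\Theta'=\exp_\Theta(\chi w).\tag{5.2}$$
Then $\Theta'|_\Sigma=\mathrm{id}$ and $\Theta'|_{\mathcal C}=\iota'$. If $\iota'\to\iota$, then $\Theta'\to\Theta$. If $\iota'$ and $\iota$ agree to infinite order along $S$, then $\Theta'$ and $\Theta$ agree to infinite order along $\Sigma$.

## 6. Proof of the Theorem

### Existence

Let $g_*$ be a formal solution. Shrink $\tau$ so that $g_*$ is admissible on $\mathcal C_\tau$ and $e^{2\omega_*}=\frac1d\operatorname{tr}_\sigma\gamma_*$ defines a function $\omega_*$. Put $p_*=(g_*,0,\omega_*)$. The error
$$\rho=(0,\sigma,s,s,0)-\mathcal P(p_*)$$
is flat. For the component $B_2$ this follows from the Gauss equation.

Let $\zeta$ be a compactly supported function equal to $1$ near $0$. Since $\rho$ is flat, $\rho_j=\zeta(jt)\rho\to0$ in $C^\infty$. Corollary 6, with $p_j=p_*$, gives a flat $X$ such that $p_*+X$ solves (4.1) for small $t$.

By Lemma 4 its metric solves (1.1) and (1.2) there. It induces $(q,K,\alpha)$ because $X$ is flat.

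### Continuous dependence

Write $g=\Theta^*\hat g$ near $\Sigma$. By Lemma 7, the Taylor series determined by $\mathcal D_j$ converge to those of $\hat g$ and $\iota$.

The map taking a smooth field to its Taylor series is a continuous surjection of Fréchet spaces, by Borel's lemma, and is therefore open. So we can choose $\hat g_j\to\hat g$ and $\iota_j\to\iota$ with the series determined by $\mathcal D_j$. Formula (5.2) gives embeddings $\Theta_j\to\Theta$.

Patch $\Theta_j^*\hat g_j$ to $g$ with a fixed cutoff in $t$. This produces formal solutions $g_j^0$ for $\mathcal D_j$ on $M_\tau$, with $g_j^0\to g$.

Choose representatives $\sigma_j\to\gamma$, and define $p_j=(g_j^0,0,\omega_j)$ as in the existence proof. The errors
$$\rho_j=(0,\sigma_j,s_j,s_j,0)-\mathcal P(p_j)$$
are flat. They tend to zero because $g$ is an exact solution. Corollary 6 and Lemma 4 give the solutions $g_j\to g$ on $M_\tau$.

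### Geometric uniqueness

Extend the given diffeomorphisms to a neighbourhood of $\Sigma$ and pull back $g'$. We may then assume that $g$ and $g'$ have the same data on the same manifold. We shrink the slab as needed.

*Step 1: agreement to infinite order.* Write $g=\Theta_1^*\hat g_1$ and $g'=\Theta_2^*\hat g_2$. By Lemma 7, the pairs $(\hat g_1,\iota_1)$ and $(\hat g_2,\iota_2)$ have the same Taylor series.

Apply (5.2) to $\Theta_1$ and $\iota_2$, obtaining $\Theta'$. Then $\Theta_2^{-1}\circ\Theta'$ is a diffeomorphism between neighbourhoods of $\Sigma$ in $M$ that fixes $\Sigma\cup\mathcal C$ pointwise. After pulling back $g'$ by it, $g'-g$ is flat.

*Step 2: wave gauge.* Solve for a wave map $\Phi$ from $(M,g')$ into an extension of $(M,g)$, equal to the identity on $\mathcal C$ and to infinite order along $\Sigma$. The identity solves this semilinear Dirichlet problem up to a flat error, so (W) applies.

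Near $\Sigma$, the map $\Phi$ is a diffeomorphism onto a neighbourhood of $\Sigma$ in $M$. Replace $g'$ by $\Phi_*g'$. Then $k=g'-g$ is flat and
$$g'^{ij}\big(\Gamma(g')-\Gamma(g)\big)^l_{ij}=0.$$
It follows that $\beta(k)$ is quadratic in $(k,\nabla k)$, with smooth coefficients.

Take $\sigma=\gamma$ and write $\gamma'=e^{2\omega}\gamma$, so that $\omega$ is flat. Since $\mathcal P(g',0,\omega)=\mathcal P(g,0,0)$, Taylor's formula gives
$$\mathcal P'(g,0,0)(k,0,\omega)=Q.\tag{6.1}$$
Here $Q$ is quadratic in $(k,\omega)$ and their derivatives of order at most two, with smooth coefficients.

*Step 3: passing to the gauge of Section 4.* We look for a flat vector field $Z$, with $Z=\varphi n$ on $\mathcal C$, such that $h=k-\mathcal L_Zg$ satisfies $\beta(h)=0$ and (4.7), with $V=0$ and $\dot\omega=\omega$. The first requirement is
$$\Box_gZ+\Lambda'Z=\beta(k).\tag{6.2}$$
Put $Z_n=g(Z,n)$ and $Z_T=g(Z,T)$. When $Z^\top=0$ on $\mathcal C$, we have
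$$\tfrac12\operatorname{tr}_g\mathcal L_Zg+(\mathcal L_Zg)(n,T)=(\nabla_n+T)(Z_n+Z_T)+O(Z).$$
So the required boundary conditions are
$$Z^\top=0,\qquad(\nabla_n+T)(Z_n+Z_T)=O(Z)+\tfrac12\operatorname{tr}_gk+k(n,T)-2\omega.$$
By (W), such a $Z$ exists.

Now $(k,0)=(h+\mathcal L_Zg,\beta(h))$. Since $V=0$ and $B_0=0$ on the background, the computations in Proposition 5 depend on $Z$ only through its boundary value $\varphi n$. Thus $(h,\varphi,(d-1)\omega+\lambda\varphi)$ solves (L1)–(L6), with data obtained from (6.1). Proposition 1 gives
$$\|h\|_{m+1}+\|\varphi\|_{m+1}+\|\omega\|_{m+1}\le C\|Q\|_{m+4}.$$
The Dirichlet estimate for (6.2) gives $\|Z\|_{m+1}\le C(\|\varphi\|_{m+1}+\|\beta(k)\|_m)$. Therefore, on $M_\eta$,
$$\|k\|_m+\|\omega\|_m\le C\big(\|Q\|_{m+4}+\|\beta(k)\|_m\big),\tag{6.3}$$
with $C$ independent of $\eta$.

*Step 4: absorbing the quadratic terms.* Take $m=10$. Each derivative appearing on the right of (6.3) is a sum of products of a bounded function and two derivatives of $(k,\omega)$, of total order at most $18$.

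One of the two factors has order at most $9$. Its $L^2$ norm on $M_\eta$ or $\mathcal C_\eta$ is at most $C(\|k\|_{10}+\|\omega\|_{10})$. The other factor tends to zero uniformly as $\eta\to0$, because $k$ and $\omega$ are flat. Hence
$$\|k\|_{10}+\|\omega\|_{10}\le o(1)\big(\|k\|_{10}+\|\omega\|_{10}\big).$$
So $k=0$ on $M_\eta$ for small $\eta$. The diffeomorphisms in Steps 1 and 2 fix $\Sigma\cup\mathcal C$ pointwise, so the resulting isometry extends the given maps.

### Generality

Let $T$ be the unit normal of $S_t$ in $\mathcal C$. Then $P(T^\flat,T^\flat)=-(\lambda+\sum\kappa_i)$, and the eigenvalues of $P$ on $\mathcal H$ are $\lambda+H-\kappa_i$. This proves the criterion (1.4). By compactness it holds for all large $\lambda$.

Finally, let $(q,K)$ satisfy the constraints and let $\alpha$ be given. The spatial Einstein equations determine a formal series $-dt^2+q_t$ over $\Sigma$. By the constraints and the contracted Bianchi identity, this series satisfies all of (1.1). Realize it by a smooth metric near $\Sigma$ in $\mathbb R\times\tilde\Sigma$.

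Choose any timelike hypersurface issuing from $S$ with angle $\alpha$, and parametrize a thin slab bounded by it as $M_\tau$. The resulting metric is a formal solution for its own boundary data $([\gamma],R_\gamma+2\lambda H)$. It is admissible for all large $\lambda$ by (1.4). ∎
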